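\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{condition}{Assumption}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[thm]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\HF}{\mathbb H^{\rm F}}
\newcommand{\Hg}{H_{\rm gas}}
\newcommand{\bx}{\mathbf x}
\newcommand{\tp}{\tilde\psi}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\spec}{spec}

\title{Microscopic derivation of the Fr\"ohlich polaron energy\\ for a dilute Bose gas in the thermodynamic limit}
\author{Claude}
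\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one impurity in the ground state of a three-dimensional Bose gas with a fixed repulsive pair potential of finite range. The volume is sent to infinity at fixed chemical potential, and only afterwards is the gas taken to be dilute. We prove that the energy needed to insert the impurity, minus its mean-field value, converges to the ground state energy of the Fr\"ohlich Hamiltonian on $\R^3$, at any strength of the effective coupling. For impurity potentials of slowly shrinking range we obtain the renormalized Bogoliubov--Fr\"ohlich Hamiltonian.
\end{abstract}

\section{Introduction and main results}

\subsection{The polaron}

An impurity in a Bose--Einstein condensate surrounds itself with phonons and becomes a \emph{Bose polaron}. Its standard description \cite{GD} is the Fr\"ohlich Hamiltonian
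\begin{equation}\label{HF}
\HF=-\frac{\Delta_y}{2M}+W(y)+\int\omega(k)\,b_k^*b_k\,dk+\int\frac{|k|}{\sqrt{\omega(k)}}\big(\hat w(k)e^{-iky}b_k^*+{\rm h.c.}\big)\frac{dk}{(2\pi)^{3/2}}
\end{equation}
on $L^2(\R^3)\otimes\mathcal F(L^2(\R^3))$. Here $y$ is the position of the impurity, $M$ its mass and $W$ an external potential. The impurity--boson potential is $w$, with $\hat w(k)=\int w(x)e^{-ikx}dx$, and $\omega(k)=\sqrt{k^4+2gk^2}$ is Bogoliubov's dispersion relation.

My\'sliwy and Seiringer \cite{MS} derived the analogue of \eqref{HF} on the unit torus from the many-body problem in the mean-field limit. They left open the case of short-range forces, and in particular the thermodynamic limit. They also conjectured that a renormalized model with point coupling appears for interactions of shorter range \cite[Remarks 1.4 and 1.5]{MS}. Lampart \cite{La} constructed that model. Lampart and Triay \cite{LT,LT2} derived it in the Gross--Pitaevskii regime, where the box has the size of the healing length. The mean-field dynamics was treated on the torus in \cite{LP}, and in \cite{LPS} in volumes much smaller than the cube root of the density.

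The spectral results among these rely on the gap of a small box. In the thermodynamic limit there is no gap, and the polaron energy is a bounded difference of two extensive energies. It is therefore invisible in expansions of the energy per volume, such as the Lee--Huang--Yang formula \cite{YY,FS} and its version for mixtures \cite{Ol}. Nor is it determined by the recently announced results on condensation and depletion \cite{OAI}, which we do not use. The purpose of this paper is to compute it.

\subsection{The dilute Bose gas with an impurity}

The bosons have mass $1/2$ and interact through a fixed potential $V$ with scattering length $\mathfrak a$. We put $g=8\pi\mathfrak a$ and let the chemical potential be $g\varrho$, where $\varrho$ is small. We measure lengths in units of $N=\varrho^{-1/2}$, which is the healing length up to a constant. In these units the density is $N$ to leading order, the chemical potential is $g$, and the pair potential is $v(x)=N^2V(Nx)$. On the Fock space $\mathcal F$ over the torus $\T=\R^3/L\mathbb Z^3$, the gas is described by
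\begin{equation}
\Hg=\sum_i(-\Delta_{x_i}-g)+\sum_{i<j}v(x_i-x_j).
\end{equation}
Functions on $\R^3$ are periodized when they are used on $\T$. With the impurity, the Hamiltonian is
\begin{equation}\label{ham}
H_{N,L}=-\frac{\Delta_y}{2M}+W(y)+\Hg+\frac1{\sqrt N}\sum_iw(x_i-y)
\end{equation}
on $L^2(\T)\otimes\mathcal F$. The factor $N^{-1/2}$ is the one used in \cite{MS}. The \emph{polaron energy} is
\begin{equation}
\cE_{N,L}(w)=\inf\spec H_{N,L}-\inf\spec\Hg .
\end{equation}
The Gross--Pitaevskii regime corresponds to fixed $L$. We let $L\to\infty$ at fixed $N$.

\begin{condition}[Assumptions on the potentials]\label{assum}
Let $\kappa>0$ and $\la x\ra=(1+|x|^2)^{1/2}$.
\begin{enumerate}
\item $V\geq0$ is bounded, radial and compactly supported, with $\mathfrak a>0$.
\item $w\in C^3(\R^3)$ is real, and $|\partial^\alpha w(x)|\leq N^\kappa\la x\ra^{-4}$ for $|\alpha|\leq3$.
\item $W$ is real, measurable and compactly supported, and $|W|\leq N^\kappa$.
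\end{enumerate}
\end{condition}

\subsubsection{Motivation of the Fr\"ohlich Hamiltonian}

The last term in \eqref{ham} equals $\sqrt N\int w+\phi(w_y)$, where $w_y=w(\cdot-y)$ and
\begin{equation}
\phi(f)=N^{-1/2}\sum_if(x_i)-N^{1/2}\int f
\end{equation}
is the density fluctuation. Bogoliubov's theory replaces $\Hg$ by $\dG(\omega)$ plus a constant. It replaces $\phi(f)$ by the free field
\begin{equation}
\varphi(f)=b(Af)+b^*(Af),\qquad A(k)=|k|\,\omega(k)^{-1/2},
\end{equation}
where $A$ and $\omega$ act as Fourier multipliers. This leads to \eqref{HF}, whose ground state energy we denote by $E^{\rm F}(w)$.

\subsection{Main results}

\subsubsection{Theorem 1: the polaron energy}

\begin{thm}\label{thm1}
There is an absolute constant $\kappa>0$ with the following property. Under Assumption~\ref{assum}, for all $N\geq N_0$,
\begin{equation}
\limsup_{L\to\infty}\Big|\cE_{N,L}(w)-\sqrt N\int w-E^{\rm F}(w)\Big|\leq CN^{-\kappa},
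\end{equation}
where $C$ and $N_0$ depend only on $V$ and $M$.
\end{thm}

\begin{rem}
The potential $w$ may have either sign and need not be small. The theorem thus contains all orders in the coupling, and reaches into the strong coupling regime. The gas enters only through $\mathfrak a$. External potentials are included because the response to a weak trap is one way of defining the effective mass \cite{LS}.
\end{rem}

\begin{rem}
The theorem also gives information on the polaron cloud. Fix $W$, $w$ and $f\in C_c^3(\R^3)$, and use a ground state of $H_{N,L}$ as a trial state for the potential $w+sf$. It follows that every limit point of the expectation of $\phi(f_y)$, as $L\to\infty$ and then $N\to\infty$, lies between the one-sided derivatives of the concave function $s\mapsto E^{\rm F}(w+sf)$ at $s=0$.
\end{rem}

\subsubsection{Theorem 2: the contact limit}

Let $W=0$ and $g_{\rm I}\in\R$. Denote by $\HF_r$ the operator \eqref{HF} with $\hat w(k)=g_{\rm I}\mathbf 1(|k|\leq r)$. Lampart \cite{La} gave explicit numbers $\Sigma(r)=\Sigma_1(r)+\Sigma_2(r)$, with $\Sigma_1\sim e_1r$ and $\Sigma_2\sim e_2\log r$, such that $\HF_r-\Sigma(r)$ converges in norm resolvent sense as $r\to\infty$. The limit $\mathbb H^{\rm BF}$ is the renormalized Bogoliubov--Fr\"ohlich Hamiltonian. It is bounded below, and (see also \cite[Section 3]{HL})
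\begin{equation}\label{ren}
\lim_{r\to\infty}\big(\inf\spec\HF_r-\Sigma(r)\big)=\inf\spec\mathbb H^{\rm BF}.
\end{equation}
Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\begin{thm}\label{thm2}
Let $V$ be as in Assumption~\ref{assum}, $0<\beta<\kappa/10$, $r=N^\beta$ and $\hat w_N(k)=g_{\rm I}\,\chi(r(|k|-r))$. Then
\begin{equation}
\lim_{N\to\infty}\limsup_{L\to\infty}\big|\cE_{N,L}(w_N)-\sqrt N g_{\rm I}-\Sigma(N^\beta)-\inf\spec\mathbb H^{\rm BF}\big|=0 .
\end{equation}
\end{thm}

\begin{rem}
For the ground state energy, this establishes the conjecture of \cite{MS} in the thermodynamic limit, including the logarithmic term.
\end{rem}

\begin{rem}
We make no attempt to optimize $\kappa$, and $\beta$ is small. Our results therefore do not contain those of \cite{LT}, which allow impurity potentials of range $N^{-1/2}$ in a box of fixed size. We also do not treat hard cores, the canonical ensemble or the energy at nonzero total momentum.
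\end{rem}

\begin{rem}
We never estimate the energy of the gas. Instead, we couple the impurity to the gas with strength $\cos\theta$ and to an independent free field with strength $\sin\theta$, and show that the ground state energy hardly depends on $\theta$. This is an operator version of Gaussian interpolation, as used for spin glasses in \cite{GT}. The derivative in $\theta$ involves only the equations of motion near the impurity, which we obtain from the Schr\"odinger equation. Two further ideas have classical precedents: differential inequalities for reduced densities \cite{HO}, and bounds on fluctuations by sum rules \cite{PS}. The only many-body result we import is a lower bound of Lieb and Yngvason.
\end{rem}

Section~\ref{s2} analyzes the ground state at short distances, Section~\ref{s3} proves local condensation, and Section~\ref{s4} derives Bogoliubov's equations. The theorems are proved in Sections~\ref{s5} and~\ref{s6}.

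Throughout, $\Lambda=N^\kappa$ with $\kappa$ small, $N$ is large, and $L\geq N$. Constants $C$ and $c$ may depend on $V$, $M$ and $\kappa$. The letter $m$ denotes an absolute constant, \emph{independent of $\kappa$}, which may change from line to line. We write $X\lesssim Y$, or $X=O(Y)$, if $|X|\leq C\Lambda^mY$. Test functions are real, and $f_x=f(\cdot-x)$.

\section{Auxiliary considerations}\label{s2}

We call a Hamiltonian \emph{admissible} if it has the form
\begin{equation}
H=\Hg+H_{\rm aux}+N^{-1/2}\sum_ih(x_i,z)\qquad\text{on }L^2(\Omega)\otimes\mathcal F .
\end{equation}
Here $z$ ranges over an open set $\Omega$ of any finite dimension, and $h$ is real with $|h|\leq C\Lambda$. The operator $H_{\rm aux}$ is a Dirichlet Schr\"odinger operator on $\Omega$ with constant masses and real potential, bounded below and with compact resolvent. All estimates in Sections~\ref{s2}--\ref{s4} are uniform in $H_{\rm aux}$, $h$ and $L$.

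The Neumann ground state energy of $\ell$ bosons in a unit cube, with scattering length $a$, is at least $4\pi a\ell^2(1-CY^{1/17})$, provided that $Y=4\pi\ell a^3/3$ is small and $a\leq cY^{6/17}$ \cite[Theorem 2.4]{LSSY}. We apply this with $a=\mathfrak a/N$ and $\ell$ a large multiple of $N$. Since the energy is superadditive in $\ell$, we obtain for every $\tau>0$, every unit cube $Q$ and large $N$
\begin{equation}\label{LY}
H_Q:=\int_Q\nabla a_x^*\nabla a_x+\frac12\iint_{Q^2}v(x-x')a_x^*a_{x'}^*a_{x'}a_x\geq\tau\int_Qa_x^*a_x-C_\tau N .
\end{equation}
Averaging over $Q$ shows that the energy of the $\ell$-particle sector tends to infinity with $\ell$. Hence $H$ has a normalized ground state $\Psi$ with a definite particle number, and we may take $\Psi\geq0$. Let $E$ be its energy and $K=H-E$. Then $K\geq0$ in \emph{all} sectors.

Put $\psi_x=N^{-1/2}a_x$, $\psi(f)=\int f\psi_x$ and $\nu(f)=\int f\psi_x^*\psi_x$. Let $\tilde v=Nv$, so that $\int\tilde v=\int V$, and $U_x=\nu(\tilde v_x)$. The Schr\"odinger equation says that the vectors $\Psi_k(\bx)=\psi_{x_1}\cdots\psi_{x_k}\Psi$ satisfy
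\begin{equation}\label{pull}
\Big(K-\Delta_\bx+\sum_{i<j\leq k}v(x_i-x_j)\Big)\Psi_k=F_k:=\sum_{i\leq k}\big(g-U_{x_i}-N^{-1/2}h(x_i)\big)\Psi_k .
\end{equation}
The first lemma bounds all correlation functions pointwise.

\begin{lemma}\label{crude}
For every $k$ and $N\geq N_0(k)$, we have $\sup_\bx\|\Psi_k(\bx)\|\leq C_k$.
\end{lemma}

\begin{proof}
Let $r_k=\|\Psi_k\|^2$. From \eqref{pull} and $K\geq0$,
\begin{equation}\label{sub}
-\tfrac12\Delta r_k+\|\nabla\Psi_k\|^2+\la\Psi_k,U_{x_1}\Psi_k\ra\leq k(g+1)r_k .
\end{equation}
Let $I_k<\infty$ be the supremum of the integrals of $r_k$ over products $Q_1\times\dots\times Q_k$ of unit cubes, and $I_0=1$. Integrate \eqref{sub} against a bump function equal to one on such a product. Together with \eqref{LY}, this gives
\[
C_k'I_k\geq\frac1N\int_{Q_2\times\dots\times Q_k}\la\Psi_{k-1},H_{Q_1}\Psi_{k-1}\ra\geq\tau\int_{Q_1\times\dots\times Q_k}r_k-C_\tau I_{k-1}.
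\]
With $\tau=C_k'+1$ we get $I_k\leq C_\tau I_{k-1}$. The mean value inequality for the subsolution $r_k$ completes the proof.
\end{proof}

By the commutation relations and the Cauchy--Schwarz inequality, any family of vectors $\Theta_x$ satisfies
\begin{equation}\label{cre}
\Big\|\int f(x)\psi_x^*\Theta_x\Big\|^2\leq\frac1N\int f^2\|\Theta_x\|^2+\iint|f(x)f(x')|\,\|\psi_{x'}\Theta_x\|^2 .
\end{equation}
This remains true if $\psi$ is replaced on both sides by its image under a Fourier multiplier with values in $[0,1]$.

Set $[f]=\|f\|_1+N^{-1}\|f\|_\infty$. We call $\Theta$ \emph{tame} if $\sup_\bx\|\psi_{x_1}\cdots\psi_{x_k}\Theta\|\leq N^m$ for each $k\geq0$ and $N\geq N_0(k)$, with $m$ independent of $k$. By Lemma~\ref{crude}, $\Psi$ is tame. Tameness is preserved by $\psi_x$ and by pointwise domination. By \eqref{cre} it is also preserved by $\Theta_x\mapsto\int f\psi_x^*\Theta_x$ if $[f]\leq N^m$. Thus all vectors to which we apply the next lemma are tame. The lemma says that smeared fields act on them almost like bounded operators.

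\begin{lemma}\label{tame}
Let $\Theta$ and $\Theta_x$ be uniformly tame, with norms at most $\varepsilon$, where $\varepsilon\geq N^{-5}$. Then $\psi(f)\Theta$, $\nu(f)\Theta$ and $\int f\psi_x^*\Theta_x$ have norm at most $2\Lambda[f]\varepsilon$.
\end{lemma}

\begin{proof}
Let $[f]=1$ and $\nu=\nu(|f|)$. Normal ordering gives $\la\Theta,\nu^p\Theta\ra\leq C_pN^{2m}$ for all $p$. Splitting according to whether $\nu\leq\Lambda$, and taking $p$ large, we get $\la\Theta,\nu^j\Theta\ra\leq2\Lambda^j\varepsilon^2$ for $j=1,2$. Now use $\|\psi(f)\Theta\|^2\leq\la\Theta,\nu\Theta\ra$ and \eqref{cre}.
\end{proof}

Fix a smooth radial function $\sigma:\R^3\to[0,1]$ equal to $1$ for $|k|\leq1$ and to $0$ for $|k|\geq2$. Let $S_\lambda$ be the multiplier $\sigma(k/\lambda)$, and set
\[
D_\lambda=S_{2\lambda}-S_\lambda,\qquad\psi^\lambda=S_\lambda\psi,\qquad\tp=\psi^{N^{1/3}} .
\]
The kernel of $S_\lambda$ has $[\,\cdot\,]\leq C$ for $\lambda\leq N^{1/3}$. We also define
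\begin{equation}\label{defG}
\cG(f)=[\psi(f),\Hg]=\psi(-\Delta f-gf)+\int fU_x\psi_x ,
\end{equation}
so that $[\psi(f),K]=\cG(f)+N^{-1/2}\psi(hf)$. The third lemma replaces the interaction by its scattering length.

\begin{lemma}\label{short}
For $\lambda\geq1$,
\begin{equation}\label{dyad}
\sup_x\|D_\lambda\Psi_1(x)\|\leq C\min\{\lambda^{-2}+(N\lambda)^{-1/2},\,N\lambda^{-2}\}.
\end{equation}
In particular $\|(\psi_x-\tp_x)\Psi\|\leq CN^{-2/3}$, and $\Psi_1$ is uniformly H\"older continuous. Moreover,
\begin{equation}\label{eom}
\Big\|\Big(\cG(f)-\psi(-\Delta f-gf)-g\int f\psi_x^*\tp_x^2\Big)\Psi\Big\|\lesssim N^{-2/3}[f]+N^{-1}[\nabla f].
\end{equation}
\end{lemma}

\begin{proof}
Say that $f$ on $\T^k$ has \emph{scale} $\lambda$ if $|f|\leq C\prod_i\lambda^3(1+\lambda|x_i-x_i^0|)^{-4}$ for some $\bx^0$. We have
\begin{equation}\label{Uid}
\int f(x)U_x\psi_x\,dx=\int dr\,\tilde v(r)\int dx\,f(x+r)\,\psi_x^*\psi_{x+r}\psi_x .
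\end{equation}
Hence \eqref{cre} and Lemma~\ref{crude} give, for $k=1,2$ and $f$ of scale $\lambda$,
\begin{equation}\label{source}
\Big\|\int fF_k\Big\|\leq C(1+N^{-1/2}\lambda^{3/2}),\qquad\Big\|\int f\,v(x_1-x_2)\Psi_2\Big\|\leq C\lambda^3/N .
\end{equation}
They also give $\|F_1(x)\|\leq C(1+N^{-1/2}\|\tilde v\|_2)\leq CN$.

Let $\mathsf T_s=e^{-sK}e^{s\Delta}$. The kernel of $e^{s\Delta}(S_{2\lambda}^{\otimes k}-S_\lambda^{\otimes k})$ is $e^{-s\lambda^2/2}$ times a function of scale $\lambda$. Thus \eqref{dyad} follows from
\begin{equation}\label{duh}
D_\lambda\Psi_1=\int_0^\infty\mathsf T_sD_\lambda F_1\,ds .
\end{equation}

Now take $k=2$, $\lambda_0=N^{1/3}$ and $t=N^{-2/3}$. In the same way,
\[
\|\mathsf T_t(S_{2\lambda}^{\otimes2}-S_\lambda^{\otimes2})\Psi_2\|\leq C\lambda^{-2}e^{-t\lambda^2/2}(1+\lambda^3/N),
\]
and the sum over $\lambda=2^j\lambda_0$, $j\geq0$, is at most $Ct$. Also $(1-\mathsf T_t)S_{\lambda_0}^{\otimes2}\Psi_2=\int_0^t\mathsf T_sS_{\lambda_0}^{\otimes2}(F_2-v\Psi_2)\,ds$ has norm at most $Ct$. Therefore
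\begin{equation}\label{smoothpair}
\|\mathsf T_t\Psi_2(\bx)-\tp_{x_1}\tp_{x_2}\Psi\|\leq Ct .
\end{equation}

Let $\mathfrak h=-\Delta_\bx+v(x_1-x_2)$ and $Z=e^{-tK}\Psi_2$. The kernel of $e^{-s\mathfrak h}$ is dominated by the free heat kernel, so it has scale $s^{-1/2}$. By \eqref{pull} and \eqref{source},
\[
\|\Psi_2-e^{-t\mathfrak h}Z\|=\Big\|\int_0^te^{-sK}e^{-s\mathfrak h}F_2\,ds\Big\|\leq C(t+N^{-1/2}t^{1/4})\leq Ct
\]
pointwise in $\bx$. Duhamel's formula, applied to $Z$ and to the constant function, gives
\[
e^{-t\mathfrak h}Z(\bx)-(e^{-t\mathfrak h}1)(\bx)\,e^{t\Delta}Z(\bx)=-\int_0^t\!ds\!\int\!d\bx'\,e^{-s\mathfrak h}(\bx,\bx')\,v(x_1'-x_2')\big[e^{(t-s)\Delta}Z(\bx')-e^{t\Delta}Z(\bx)\big].
\]
Since $Z$ is bounded, the bracket has norm at most $C(s/t+|\bx-\bx'|/\sqrt t)$. The right side is therefore bounded by
\[
C\int_0^t\sqrt{s/t}\,\min\{N^2,N^{-1}s^{-3/2}\}\,ds\leq CN^{-2/3}\log N .
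\]

Let $f_0$ solve $(-2\Delta+V)f_0=0$ with $f_0\to1$ at infinity. Then $0\leq1-f_0\leq\mathfrak a/|x|$ and $\int Vf_0=g$. On $\R^6$, the function $f_0(N(x_1-x_2))$ is invariant under $e^{-t\mathfrak h}$, so it differs from $e^{-t\mathfrak h}1$ by at most $C/(N\sqrt t)=CN^{-2/3}$. For $|x_1-x_2|\leq C/N$, the periodic images of $v$ make an exponentially small contribution, by the Feynman--Kac formula.

We combine these estimates with \eqref{smoothpair} and with $\|(\tp_{x+r}-\tp_x)\tp_x\Psi\|\leq C\lambda_0|r|$. The result is
\[
\|\psi_{x+r}\psi_x\Psi-f_0(Nr)\,\tp_x^2\Psi\|\lesssim N^{-2/3}\qquad\text{for }r\in\operatorname{supp}\tilde v .
\]
Insert this into \eqref{Uid}, replace $f(x+r)$ by $f(x)$, and use Lemma~\ref{tame}. This proves \eqref{eom}.
\end{proof}

The last lemma of this section removes the term $\lambda^{-2}$ from \eqref{dyad}.

\begin{lemma}\label{smooth}
For $\lambda\geq\Lambda^2$, we have $\delta(\lambda):=\sup_x\|(\psi_x-\psi_x^\lambda)\Psi\|\lesssim(N\lambda)^{-1/2}$.
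\end{lemma}

\begin{proof}
Let $8\leq\lambda\leq N^{1/3}$ and $\mu=\lambda/8$. Let $f$ be the kernel of $e^{s\lambda^2/2}e^{s\Delta}D_\lambda$, centered anywhere. It contains only frequencies $|k|\geq\lambda$, so $\|\psi(f)\Psi\|\leq C\delta(\mu)$.

In $\int f\psi_x^*\tp_x^2\Psi$ we replace $\tp^2$ by $(\psi^\mu)^2$. By Lemma~\ref{tame}, this costs at most $C\Lambda^2(\delta(\mu)+N^{-2/3})$. The product $f(\psi^\mu)^2$ has frequencies $|k|\geq\lambda/2$, so $\psi^*$ can now be replaced by $(\psi-\psi^\mu)^*$ without error. By \eqref{cre} and Lemma~\ref{tame}, the resulting vector has norm at most $C\Lambda^2\delta(\mu)+CN^{-1/2}\lambda^{3/2}$. With \eqref{eom} and \eqref{duh} we obtain
\[
\|D_\lambda\Psi_1\|\leq C\Lambda^2\lambda^{-2}\delta(\lambda/8)+C\Lambda^m(N\lambda)^{-1/2}.
\]
For $\lambda\geq N^{1/3}$ the same bound follows from \eqref{dyad}. Hence $\bar\delta(\lambda)=\sup_{\lambda'\geq\lambda}(N\lambda')^{1/2}\delta(\lambda')$ satisfies
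\[
\bar\delta(\lambda)\leq C\Lambda^2\lambda^{-2}\bar\delta(\lambda/8)+C\Lambda^m,\qquad\bar\delta(1)\leq CN^{1/2}.
\]
Iterating $\lceil1/\kappa\rceil$ times, starting from $\lambda=\Lambda^2$, proves the claim.
\end{proof}

\section{Local condensation}\label{s3}

Let $u=\psi^{\Lambda^2}$ and $q=\psi-u$. The aim of this section is the following estimate.

\begin{proposition}\label{cond}
For every admissible Hamiltonian, all $x$ and all $f$,
\begin{equation}\label{condest}
\|(u_x^*u_x-1)\Psi\|\lesssim N^{-1/2},\qquad\|(u_x-u_0)\Psi\|\lesssim\la x\ra N^{-1/2},\qquad\|\phi(f)\Psi\|\lesssim\|f\|_1+\|f\|_\infty .
\end{equation}
\end{proposition}

We call $f$ \emph{regular} with center $x_0$ if $|\partial^\alpha f(x)|\lesssim\la x-x_0\ra^{-6}$ for each $\alpha$. Let $\mathfrak A$ be the class of polynomials, of bounded degree and with coefficients $O(1)$, in $\psi(f)$, $\psi^*(f)$ and $\nu(f)$ with regular $f$. For $P,P'\in\mathfrak A$ we write
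\[
P\equiv P'\quad\text{if}\quad\|(P-P')\Psi\|\lesssim N^{-1/2}.
\]
By Lemma~\ref{tame}, this relation is preserved by left multiplication with elements of $\mathfrak A$. All commutators lie in $N^{-1}\mathfrak A$, so it is also preserved by right multiplication and by taking adjoints. Modulo $\equiv$, we may therefore compute as if $u$ were a classical field.

Let $\eta$ be the kernel of $S_{8\Lambda^2}$. Convolution with $\eta$ leaves any product of up to three factors $u$ or $u^*$ unchanged. Define
\[
n_x=\nu(\eta_x),\qquad G_x=-\Delta u_x+g(u_x^*u_x-1)u_x,\qquad j_x=\tfrac1{2i}\big(u_x^*\nabla u_x-\nabla u_x^*\,u_x\big).
\]
We claim that
\begin{equation}\label{replace}
\partial^\alpha n_x\equiv\partial^\alpha(u_x^*u_x)\quad(|\alpha|\leq2),\qquad\|(\cG(\eta_x)-G_x)\Psi\|\lesssim N^{-1/2}.
\end{equation}
To see this, start from the definition of $n_x$ and from \eqref{eom}. Replace each annihilation operator by $u$, using Lemmas~\ref{tame} and~\ref{smooth}. Then write $\psi^*=u^*+q^*$. The part with $q^*$ is $O(N^{-1/2})$ by \eqref{cre}, applied to $q$.

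The next lemma shows that $u$ solves the Gross--Pitaevskii equation and carries no current.

\begin{lemma}\label{sum}
If $P\in\mathfrak A$ is a polynomial in the $\psi(f)$ and $\psi^*(f)$ alone, then $\|K^{1/2}P\Psi\|\lesssim N^{-1/2}$. Moreover, $G_x\equiv0$ and $j_x\equiv0$.
\end{lemma}

\begin{proof}
Since $K\Psi=0$,
\[
\|K^{1/2}P\Psi\|^2+\|K^{1/2}P^*\Psi\|^2=\la\Psi,[P^*,[K,P]]\Psi\ra .
\]
Only the following part of $K$ contributes to the commutator:
\[
N\int\psi_x^*(-\Delta-g+N^{-1/2}h)\psi_x+\frac N2\iint\tilde v(x-x')\psi_x^*\psi_{x'}^*\psi_{x'}\psi_x .
\]
After normal ordering, every term of the double commutator has at least two contractions, each of which gives a factor $N^{-1}$. At least one contraction attaches a regular function to $x$ or $x'$. This function makes the integral converge and absorbs the Laplacian. By Lemma~\ref{crude}, every term is $O(N^{-1})$, which proves the first claim.

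By \eqref{replace}, $\|G_x\Psi+K\psi(\eta_x)\Psi\|\lesssim N^{-1/2}$. We take the inner product with $G_x\Psi$ and apply the first claim to $G_x$ and to $\psi(\eta_x)$. This gives $\|G_x\Psi\|^2\lesssim N^{-1}+N^{-1/2}\|G_x\Psi\|$, that is, $G_x\equiv0$.

Fix a direction, let $j$ be the corresponding component of $j_x$, and set $J=\frac1{2i}\int\eta_x(\psi^*\partial\psi-\partial\psi^*\psi)$. The diamagnetic inequality, for the vector potential $\pm N^{-1/2}\eta_x$ in this direction, gives
\[
\pm2\sqrt NJ\leq K+\nu(\eta_x^2).
\]
By polarization, the first claim and Lemma~\ref{tame},
\begin{equation}\label{jJ}
|\la j\Psi,J\Psi\ra|\lesssim N^{-1/2}\big(N^{-1/2}+\|j\Psi\|\big).
\end{equation}

Now insert $\psi=u+q$ into $J$. The terms without $q$ give $j$. In the terms linear in $q$ we move the derivative off $q$. As in \eqref{replace}, they then map $\Psi$ to a vector of norm $O(N^{-1/2})$. The quadratic terms contribute expressions of the form
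\[
\int f(x')\,\la q_{x'}j\Psi,\partial^\alpha q_{x'}\Psi\ra\,dx',\qquad|\alpha|\leq1,\quad f\in\{\eta_x,\partial\eta_x\}.
\]
In the right factor we expand $q=\sum_\lambda D_\lambda\psi$ over $\lambda=2^i\Lambda^2$, $i\geq0$. The terms with $\lambda<64\Lambda^2$ are $O(N^{-1})$. For larger $\lambda$, the frequency supports allow us to replace the left $q$ by $\psi-\psi^{\lambda/4}$, which commutes with $j$. By \eqref{dyad} and Lemmas~\ref{tame} and~\ref{smooth}, the sum of these terms is
\[
\lesssim\sum_\lambda\big((N\lambda)^{-1/2}+N^{-5}\big)\,\lambda\min\{(N\lambda)^{-1/2},N\lambda^{-2}\}\lesssim N^{-1}.
\]
Together with \eqref{jJ}, this yields $\|j\Psi\|^2\lesssim N^{-1}+N^{-1/2}\|j\Psi\|$.
\end{proof}

For a classical field with $n=|u|^2$, one has
\[
\bar u\nabla u=\tfrac12\nabla n+ij,\qquad\tfrac12\Delta n=|\nabla u|^2+gn(n-1)-\operatorname{Re}\bar uG .
\]
Lemma~\ref{sum} and \eqref{replace} therefore imply
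\begin{equation}\label{closed}
n_x\nabla u_x\equiv\tfrac12u_x\nabla n_x,\qquad\cR_x:=\tfrac12n_x\Delta n_x-\tfrac14|\nabla n_x|^2-gn_x^2(n_x-1)\equiv0 .
\end{equation}
The operators $n_x$ are multiplication operators. We may thus regard $n$ as a smooth real random function under the probability measure $\Psi^2$, whose expectation we denote by $\E$. In this language, $\E\cR_x^2\lesssim N^{-1}$.

\begin{lemma}\label{dens}
We have $n_x\equiv1$.
\end{lemma}

\begin{proof}
\emph{Step 1: upper bound.} Where $n>1$, we have $\frac12\Delta n\geq g(n-1)-|\cR|$. Hence
\[
\tfrac14\Delta(n-1)_+^2\geq\tfrac g2(n-1)_+^2-\cR^2/2g .
\]
Taking expectations and using the maximum principle on $\T$, we get $\E(n_x-1)_+^2\lesssim N^{-1}$.

Let $\zeta$ be the kernel of $S_{\Lambda^2}$, and $\Theta=((n_x-1)_++\|\eta\|_\infty/N)\Psi$. Then $|(n_x-1)_+u_x\Psi|\leq\psi(|\zeta_x|)\Theta$ pointwise. Also $\|(n_x-1)q_x\Psi\|\lesssim N^{-1/2}$. By Lemma~\ref{tame},
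\begin{equation}\label{plus}
\|(n_x-1)_+\psi_x\Psi\|\lesssim N^{-1/2}.
\end{equation}

\emph{Step 2: the mean density is bounded below.} Let $\gamma(x,x')=\la\psi_{x'}\Psi,\psi_x\Psi\ra$, which is symmetric and nonnegative. It differs from $\la\psi_{x'}\Psi,u_x\Psi\ra$ by $O(N^{-1/2})$. We use $G_x\equiv0$, then the pointwise positivity of $\psi_x\Psi$ and $\psi_{x'}\Psi$, and finally \eqref{plus}:
\[
-\Delta_x\la\psi_{x'}\Psi,u_x\Psi\ra=g\la\psi_{x'}\Psi,(1-n_x)\psi_x\Psi\ra+O(N^{-1/2})\geq-C\Lambda^mN^{-1/2}.
\]
The mean value inequality, applied in both variables on a ball $B=B_r(x)$ of fixed radius, gives
\begin{equation}\label{mean}
\gamma(x,x)\geq|B|^{-2}\iint_{B\times B}\gamma-C\Lambda^mN^{-1/2}.
\end{equation}

Choose $r$ so large that there is a real $f\in C_c^\infty(B_{r-1}(x))$ with $\|f\|_2=1$ and $\|\nabla f\|_2^2\leq g/4$. We add one particle in the state $f$ to $\Psi$, without symmetrizing. The bosonic ground state energy equals the unrestricted one, so
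\[
0\leq\frac g4-g+\iint f(x')^2\,\tilde v(x'-x'')\,\gamma(x'',x'')+CN^{-1/2}\Lambda .
\]
Hence $\gamma(x_0,x_0)\geq g/(2\int V)$ at some $x_0\in B_{r-1/2}(x)$. By the H\"older continuity of $\Psi_1$, we have $\gamma\geq c$ on a neighborhood of $(x_0,x_0)$ of fixed size. Now \eqref{mean} and \eqref{replace} show that $\E n_x\geq4c_0$ for all $x$, with a constant $0<c_0<1$ depending only on $V$.

\emph{Step 3: low densities are rare.} The operator $H+n_x$ is again admissible, with $h$ replaced by $h+N^{-1/2}\eta_x$. By Step 2, applied to its ground state, its energy is at least $E+4c_0$. In other words,
\[
K+n_x\geq4c_0 .
\]
Let $F$ be a fixed smooth function equal to $1$ on $(-\infty,c_0]$ and to $0$ on $[2c_0,\infty)$. We test this inequality with $F(n_x)\Psi$. The ground state representation gives
\[
2c_0\,\E F(n_x)^2\leq\E\sum_i|\nabla_{x_i}F(n_x)|^2\leq CN^{-1}\,\E\,\nu(|\nabla\eta_x|^2)\lesssim N^{-1}.
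\]
By Lemma~\ref{tame}, applied to $\mathbf 1(n_x\leq c_0)\Psi$, it follows that
\begin{equation}\label{rare}
\E\big[(1+n_x^2+|\nabla n_x|^2+|\Delta n_x|)\,\mathbf 1(n_x\leq c_0)\big]\lesssim N^{-1}.
\end{equation}

\emph{Step 4: lower bound.} Where $c_0<n<1$, the function $s=\sqrt n$ satisfies $\Delta s=gs(s^2-1)+\cR/s^3$. There we have
\[
\Delta(1-s)^2\geq c(1-s)^2-C\cR^2 .
\]
Let $\Phi\geq0$ be a bounded function with bounded first and second derivatives, equal to $(1-\sqrt t)_+^2$ for $t\geq c_0$. The last inequality and \eqref{rare} give $(-\Delta+c)\,\E\Phi(n_x)\leq C\Lambda^mN^{-1}$. By the maximum principle, $\E\Phi(n_x)\lesssim N^{-1}$. Together with Step 1 and \eqref{rare}, this proves $\E(n_x-1)^2\lesssim N^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cond}]
The first bound follows from Lemma~\ref{dens} and \eqref{replace}. Since $\nabla n=\nabla S_{16\Lambda^2}(n-1)$, we have $\nabla n_x\equiv0$. Then \eqref{closed} gives $\nabla u_x\equiv0$, and integration yields the second bound. For the third, write
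\[
N^{-1/2}\phi(f)=\int f\big(\psi_x^*q_x+q_x^*u_x+(u_x^*u_x-1)\big)
\]
and use \eqref{cre}, Lemmas~\ref{tame} and~\ref{smooth}, and the first bound.
\end{proof}

\section{Comparing the gas with the Bogoliubov field}\label{s4}

We use $u_0$ as a local phase reference and define
\[
c(f)=\sqrt N\,u_0^*\psi(f),\qquad c^*(f)=c(f)^* .
\]
These operators conserve the particle number. They play the role of the excitation operators of \cite{LNSS,MS}, but do not refer to a global condensate. We write $X\approx X'$ if
\[
|\la B\Psi,(X-X')B'\Psi\ra|\lesssim N^{-1/8}
\]
for all operators $B,B'$ on $L^2(\Omega)$ of norm at most one. This relation is stable under taking adjoints.

\begin{proposition}\label{bog}
Let $f$ be regular with center $0$. Then
\begin{equation}\label{zero}
\Big\la\Psi,\Big(g\phi(f)-\tfrac12\phi(\Delta f)+\int fh\Big)\Psi\Big\ra=O(N^{-1/8}).
\end{equation}
If moreover $\int f=0$, then
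\begin{equation}\label{bogeq}
\phi(f)\approx c(f)+c^*(f),\qquad[K,c(f)]\approx c(\Delta f)-g\big(c(f)+c^*(f)\big)-\int fh .
\end{equation}
\end{proposition}

\begin{proof}
The operators $B$ and $B'$ commute with all operators acting only on the gas. Every norm estimate for such an operator applied to $\Psi$ therefore holds for $B\Psi$ and $B'\Psi$ as well. Below, estimates ``as a form'' refer to matrix elements between these two vectors.

If $\int f=0$, then
\[
\phi(f)-c(f)-c^*(f)=\sqrt N\int f\,(\psi_x-u_0)^*(\psi_x-u_0).
\]
By \eqref{condest} and Lemma~\ref{smooth}, this is $O(N^{-1/2})$ as a form. This proves the first relation in \eqref{bogeq}.

Next we show that, for any regular $f$ with center $0$,
\begin{equation}\label{key}
\sqrt N\,u_0^*\cG(f)\approx-c(\Delta f)+g\phi(f).
\end{equation}
We use \eqref{eom} and replace $\psi$ by $\tp$, which costs $O(N^{1/2-2/3})$ as a form. The difference of the two sides of \eqref{key} then becomes $g\sqrt N\int fZ_x$, where
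\[
Z_x=u_0^*\tp_x^*\tp_x^2-u_0^*\tp_x-\tp_x^*\tp_x+1 .
\]
With $Y=u_0^*\tp_x-1$, we have the identity
\[
Z_x=(\tp_x-u_0)^*\,Y\tp_x+Y^2-[\tp_x,u_0^*]\,u_0^*\tp_x .
\]
The commutator is a number of size $O(N^{-1})$. By \eqref{condest}, both $\|Y\Psi\|$ and $\|(\tp_x-u_0)\Psi\|$ are $O(\la x\ra N^{-1/2})$. So the first and last terms are $O(\la x\ra^2N^{-1})$ as forms.

To estimate $Y^2$, write $Y=Y_1+Y_2$ with $Y_1=u_0^*\psi_x^\lambda-1$ and $\lambda=N^{1/4}$. By Lemma~\ref{smooth}, \eqref{condest} and the commutation relations,
\[
\|Y_2\Psi\|\lesssim N^{-5/8},\qquad\|Y_1\Psi\|\lesssim\la x\ra N^{-1/2},\qquad\|Y_1^*\Psi\|\lesssim\|Y_1\Psi\|+(\lambda^3/N)^{1/2}\lesssim\la x\ra N^{-1/8}.
\]
Moreover $\|[Y_2,Y_1]\Psi\|\lesssim N^{-1}$. Hence
\[
Y^2=Y_1^2+(Y+Y_1)Y_2+[Y_2,Y_1]
\]
is $O(\la x\ra^2N^{-5/8})$ as a form, by Lemma~\ref{tame}. This proves \eqref{key}.

By \eqref{condest}, $u_0^*\psi(hf)\approx\int fh$. Combining this with \eqref{defG} and \eqref{key}, we get
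\begin{equation}\label{key2}
\sqrt N\,u_0^*[K,\psi(f)]\approx c(\Delta f)-g\phi(f)-\int fh .
\end{equation}
The expectation of the left side in $\Psi$ is $\sqrt N\la u_0\Psi,K\psi(f)\Psi\ra$, which is $O(N^{-1/2})$ by Lemma~\ref{sum}. Taking real parts and using $2\operatorname{Re}\la\Psi,c(\Delta f)\Psi\ra=\la\Psi,\phi(\Delta f)\Psi\ra+O(N^{-1/8})$, we obtain \eqref{zero}.

Finally, $u_0=\psi(\zeta)$ and $\cG(\zeta)=\int\zeta(x)\cG(\eta_x)\,dx$. So \eqref{replace} and $G_x\equiv0$ imply $\|[u_0,K]B\Psi\|\lesssim N^{-1/2}$. If $\int f=0$, then also $\|\psi(f)\Psi\|\lesssim N^{-1/2}$ by \eqref{condest}. Hence $\sqrt N[K,u_0^*]\psi(f)\approx0$. Adding this to \eqref{key2} gives the second relation in \eqref{bogeq}.
\end{proof}

\section{Proof of Theorem 1}\label{s5}

\subsection{Localization and cutoffs}

We subtract $\sqrt N\int w$ from \eqref{ham}, so that the coupling is $\phi(w_y)$. Let $\cE_Q(w)$ and $E_Q^{\rm F}(w)$ be the polaron energy and the Fr\"ohlich energy when $y$ is confined to a cube $Q$ of side $\Lambda$ by Dirichlet conditions. By the IMS formula in $y$, each of the unconfined energies differs by at most $C\Lambda^{-2}$ from the infimum over $Q$ of the confined ones. It therefore suffices to compare $\cE_Q(w)$ and $E_Q^{\rm F}(w)$, uniformly in $Q$. After a translation, $Q$ is centered at the origin. Of $W$ we use only the bound $|W|\leq\Lambda$.

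Let $R=\Lambda^{m_0}$, where $m_0\geq2$ will be chosen shortly. Define
\[
w^{\rm c}=\sigma(\cdot/R)\,w,\qquad w^{\rm low}=S_{1/R}w^{\rm c},\qquad w^{\rm mid}=(S_R-S_{1/R})w^{\rm c},
\]
and for $y\in Q$ let $\rho_y=w_y-w_y^{\rm mid}-w^{\rm low}$. By Assumption~\ref{assum}, for $|\alpha|\leq2$,
\[
\|\partial_y^\alpha\rho_y\|_1+\|\partial_y^\alpha\rho_y\|_\infty\leq C\Lambda^2/R,\qquad\|\Delta w^{\rm low}\|_1+\|\Delta w^{\rm low}\|_\infty+\|w^{\rm low}\|_\infty\leq C\Lambda/R .
\]
The confined Hamiltonians with potentials $w$ and $w^{\rm mid}$ are admissible, with $\|h(\cdot,y)\|_1\leq C\Lambda$. Let $\Psi$ be the ground state of either one. The Sobolev inequality in $y\in Q$ and \eqref{condest} give
\[
\Big\|\sup_{y\in Q}|\phi(\rho_y)|\,\Psi\Big\|\leq C\Lambda^m/R .
\]
By \eqref{zero} and \eqref{condest},
\[
|\la\Psi,\phi(w^{\rm low})\Psi\ra|\leq C\Lambda^m/R+O(N^{-1/8}).
\]
The exponent $m$ in the terms $\Lambda^m/R$ does not depend on $m_0$. Using each ground state as a trial state for the other Hamiltonian, we get
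\begin{equation}\label{cut1}
|\cE_Q(w)-\cE_Q(w^{\rm mid})|\leq C\Lambda^m/R+O(N^{-1/8}).
\end{equation}

For the Fr\"ohlich model, completing the square gives
\begin{equation}\label{square}
\pm\varphi(f_y)\leq\varepsilon\,\dG(\omega)+\varepsilon^{-1}\la f,(-\Delta+2g)^{-1}f\ra\qquad(\varepsilon>0).
\end{equation}
In particular, $\dG(\omega)$ has expectation at most $C\Lambda^2$ in states whose energy is within $1$ of the infimum. Since $\|w-w^{\rm mid}\|_2\leq C\Lambda/R$, it follows that
\begin{equation}\label{cut2}
|E_Q^{\rm F}(w)-E_Q^{\rm F}(w^{\rm mid})|\leq C\Lambda^m/R .
\end{equation}
We now fix $m_0$ so that $\Lambda^m/R\leq\Lambda^{-1}$ in \eqref{cut1} and \eqref{cut2}. From here on, powers of $R$ are absorbed in the symbol $\lesssim$.

\subsection{Interpolation}

In this subsection $w$ stands for $w^{\rm mid}$. Its Fourier transform is supported in the annulus $1/R\leq|k|\leq2R$. We introduce an independent Bose field $b_x$ on $\T$, containing only the finitely many modes in this annulus, and set
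\begin{equation}
H_\theta=\Hg-\frac{\Delta_y}{2M}+W(y)+\dG(\omega)+\cos\theta\,\phi(w_y)+\sin\theta\,\varphi(w_y),\qquad0\leq\theta\leq\frac\pi2 ,
\end{equation}
with $y\in Q$. In the Schr\"odinger representation of the new field, taken in a basis of real modes, $H_\theta$ is admissible with $h=\cos\theta\,w(x-y)$. Its ground state energy $E(\theta)$ is a Lipschitz function. Where it is differentiable,
\begin{equation}\label{FH}
E'(\theta)=\cos\theta\,\la\varphi(w_y)\ra-\sin\theta\,\la\phi(w_y)\ra ,
\end{equation}
where $\la\cdot\ra$ is the expectation in the ground state $\Psi$ of $H_\theta$.

\begin{lemma}\label{inter}
We have $|E(\pi/2)-E(0)|\lesssim N^{-1/8}$, uniformly in $L$.
\end{lemma}

\begin{proof}
We first record two properties of the free field. The Schr\"odinger equation gives
\begin{equation}\label{pullb}
Kb_x\Psi=-(\omega b)_x\Psi-\sin\theta\,(Aw_y)(x)\,\Psi .
\end{equation}
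Hence $b_x\Psi=-\sin\theta\int_0^\infty e^{-tK}(e^{-t\omega}Aw)(x-y)\Psi\,dt$. On the annulus, derivatives of order $p$ of $e^{-t\omega}A\hat w$ are bounded by $C_p\Lambda^mR^pe^{-ct/R}$. Therefore, for every $p$,
\begin{equation}\label{decay}
\|b_x\Psi\|+\sup_{y\in Q}|w(x-y)|\leq C_p\Lambda^m(1+|x|/R)^{-p},
\end{equation}
with $m$ independent of $p$.

Next, let $\gamma_k=L^{-3/2}A(k)|\hat w(k)|$. The analogue of \eqref{pullb} for $p$ annihilation operators gives
\[
\Big(\sum_i\omega(k_i)\Big)\|b_{k_1}\cdots b_{k_p}\Psi\|\leq\sum_i\gamma_{k_i}\Big\|\prod_{l\neq i}b_{k_l}\Psi\Big\| .
\]
By induction, $\|b_{k_1}\cdots b_{k_p}\Psi\|\leq\prod_i\gamma_{k_i}/\omega(k_i)$. So the $p$-th factorial moment of the phonon number $\cN_{\rm ph}$ is at most $\|\omega^{-1}Aw\|_2^{2p}$. For a suitable $m$, the operator $B_x=b_x\mathbf 1(\cN_{\rm ph}\leq\Lambda^m)$ therefore satisfies, for every $p$,
\begin{equation}\label{trunc}
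\|B_x\|\lesssim1,\qquad\|(b_x-B_x)\Psi\|\leq C_pN^{-p}.
\end{equation}

We now construct the counterpart of $b$ in the gas. Let $\xi$ be the kernel of $S_{2R}-S_{1/(2R)}$, a multiplier equal to one on the annulus. For $f$ with Fourier support away from the origin, set
\[
d(f)=\tfrac12(c+c^*)(A^{-1}f)+\tfrac12(c-c^*)(Af).
\]
Then $d(Af)+d(Af)^*=c(f)+c^*(f)$. The relation \eqref{bogeq} and its adjoint say that
\[
[K,(c+c^*)(f)]\approx(c-c^*)(\Delta f),\qquad[K,(c-c^*)(f)]\approx(c+c^*)(\Delta f-2gf)-2\int fh .
\]
Note that $k^2A^{-1}=\omega A$ and $(k^2+2g)A=\omega A^{-1}$. For $|x|\leq R^2$, the functions $A^{\pm1}\xi_x$ are regular with center $0$ and have mean zero. We conclude that
\begin{equation}\label{X}
X_x:=[K,d(\xi_x)]+d(\omega\xi_x)+\cos\theta\,(Aw_y)(x)\approx0\qquad\text{for }|x|\leq R^2 .
\end{equation}
By tameness, $\|X_x\Psi\|\leq N^m$ for all $x$. We use \eqref{trunc} and \eqref{X} for $|x|\leq R^2$, and \eqref{decay} with large $p$ for $|x|>R^2$. This gives
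\begin{equation}\label{err}
\int_\T|\la b_x\Psi,X_x\Psi\ra|\,dx\lesssim N^{-1/8}.
\end{equation}
In the same way, by \eqref{bogeq} and \eqref{decay},
\begin{equation}\label{err2}
\la(\phi-c-c^*)(w_y)\ra=\int_\T\big\la w(x-y)\Psi,(\phi-c-c^*)(\xi_x)\Psi\big\ra\,dx=O(N^{-1/8}).
\end{equation}

Since $K$ is symmetric and $K\Psi=0$,
\[
\int_\T\la Kb_x\Psi,d(\xi_x)\Psi\ra\,dx=\int_\T\la b_x\Psi,[K,d(\xi_x)]\Psi\ra\,dx .
\]
We insert \eqref{pullb} on the left and the definition of $X_x$ on the right. The terms containing $\omega$ cancel exactly, and we are left with
\[
\cos\theta\,\la b^*(Aw_y)\ra-\sin\theta\,\la d(Aw_y)\ra=\int_\T\la b_x\Psi,X_x\Psi\ra\,dx .
\]
By \eqref{FH} and \eqref{err2}, twice the real part of the left side is $E'(\theta)+O(N^{-1/8})$. The lemma follows from \eqref{err} and integration over $\theta$.
\end{proof}

\subsection{The infinite volume limit}

At $\theta=0$ the free field decouples, so $E(0)=\inf\spec\Hg+\cE_Q(w^{\rm mid})$. At $\theta=\pi/2$ the gas decouples, so $E(\pi/2)=\inf\spec\Hg+E^{\rm F}_{Q,L}$. Here $E^{\rm F}_{Q,L}$ is the confined Fr\"ohlich energy for $w^{\rm mid}$, with phonon momenta in $(2\pi/L)\mathbb Z^3$.

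We claim that $E^{\rm F}_{Q,L}\to E^{\rm F}_Q(w^{\rm mid})$ as $L\to\infty$. In \eqref{HF}, the modes away from the annulus decouple. Near the annulus, replace $\omega(k)$ and $A(k)\hat w^{\rm mid}(k)e^{-iky}$ by step functions that are constant on lattice cubes of side $2\pi/L$. The resulting operator has ground state energy $E^{\rm F}_{Q,L}$. The step functions converge uniformly in $k$ and $y\in Q$, and $\omega\geq c/R$ there. The change is thus a form perturbation whose relative bound and additive constant tend to zero, uniformly in $W$. This proves the claim.

Combining it with \eqref{cut1}, \eqref{cut2} and Lemma~\ref{inter}, we arrive at
\[
\limsup_{L\to\infty}\Big|\cE_{N,L}(w)-\sqrt N\int w-E^{\rm F}(w)\Big|\leq C\Lambda^{-1}+C\Lambda^mN^{-1/8}.
\]
Since $m$ does not depend on $\kappa$, we may choose $\kappa<1/(8m+8)$. This proves Theorem~\ref{thm1}.\qed

\section{Proof of Theorem 2}\label{s6}

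For $|\alpha|\leq3$ and large $N$,
\[
\la x\ra^4|\partial^\alpha w_N(x)|\leq C\|(1-\Delta_k)^2k^\alpha\hat w_N\|_1\leq Cr^{10}\leq N^\kappa .
\]
So Theorem~\ref{thm1} applies, with $\int w_N=g_{\rm I}$.

The Fr\"ohlich Hamiltonian for $w_N$ differs from $\HF_r$ only by the coupling to the modes in the shell $r<|k|<r+1/r$. Placing these modes in their vacuum gives $E^{\rm F}(w_N)\leq\inf\spec\HF_r$. Completing the square in these modes alone, as in \eqref{square} with $\varepsilon=1$, gives
\[
E^{\rm F}(w_N)\geq\inf\spec\HF_r-\int_{r<|k|<r+1/r}\frac{g_{\rm I}^2}{k^2+2g}\,\frac{dk}{(2\pi)^3}\geq\inf\spec\HF_r-\frac{g_{\rm I}^2}r .
\]
Theorem~\ref{thm2} now follows from \eqref{ren}.\qed

\end{document}
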